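\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
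\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}

\title[The full $C^*$-algebra of $\SO_{2n+1}$ and $\Sp_{2n}$]
{The full $C^*$-algebra of $p$-adic split $\SO_{2n+1}$ and $\Sp_{2n}$:\\ Independence of the field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
Let $G_n$ be $\Sp_{2n}$ or split $\SO_{2n+1}$, with $n \geq 2$.
We prove that the full group $C^*$-algebra of $G_n(F)$ is the same, up to isomorphism,
for all $p$-adic fields $F$ and all odd primes $p$.
In particular, the unitary dual with its Fell topology does not depend on $F$.
The isomorphism respects the tempered representations and the representations of Arthur type of good parity.
The main step applies to every root datum, exceptional ones included:
the enveloping $C^*$-algebra of an affine Hecke algebra is constant on the facets
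of a finite hyperplane arrangement in the space of logarithmic parameters.
We obtain this by integrating a noncommutative vector field.
\end{abstract}

\maketitle

\section{Introduction}
All unitary representations of a locally compact group $G$, irreducible or not,
are encoded in its full $C^*$-algebra $C^*(G)$.
The spectrum of this algebra is the unitary dual, and the topology of the spectrum is weak containment.
Since Fell's work on $\SL_2(\C)$ \cite{F}, the unitary dual problem has therefore had three layers:
the set, the topological space, and the algebra.
For reductive $p$-adic groups, the reduced quotient $C^*_r(G)$ is well understood, see \cite{S1, CC}.
It sees only tempered representations.
The full algebra also contains the complementary series, their ends, and the isolated non-tempered representations.
\vskip 10pt

For $\GL_n$, the unitary dual was found by Tadi\'c \cite{T1}.
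Let $G_n$ be $\Sp_{2n}$ or split $\SO_{2n+1}$ over a $p$-adic field $F$.
Atobe and M\'inguez \cite{AM} proved that an irreducible representation of $G_n(F)$ of good parity
is unitary exactly when it is of Arthur type.
The purely bad parity case is treated in \cite{Lo}, and corank at most four in \cite{T3, LLW}.
In all these answers the arithmetic of $F$ is nearly invisible.
Tadi\'c asked whether unitarity is governed by the cuspidal reducibility points alone (see \cite{T3, HJLLZ}).
That question concerns the first layer.
We show that the field disappears from all three.

\begin{thm}\label{main}
Let $n \geq 2$, and let $F$, $F'$ be non-archimedean local fields of characteristic zero
whose residue characteristics are odd, and possibly different.
Then there is an isomorphism
\[
C^*(G_n(F)) \cong C^*(G_n(F')).
\]
It can be chosen so that the induced homeomorphism of unitary duals matches the tempered representations,
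and matches the representations of Arthur type of good parity.
\end{thm}

For example, $C^*(\Sp_{2n}(\mathbb{Q}_3)) \cong C^*(\Sp_{2n}(\mathbb{Q}_5))$,
compatibly with the maps onto the reduced $C^*$-algebras.
\vskip 10pt

Behind this is a finer statement, valid in every residue characteristic.
The algebra $C^*(G)$ is the direct sum of ideals $C^*(G)_\fs$ indexed by the Bernstein blocks $\fs$.
The \emph{shape} of a block records the multiplicities of the cuspidal representations of general linear groups
in its support, together with their reducibility points (see Section \ref{sec.classical}).

\begin{thm}\label{shape}
Let $\fs$ and $\fs'$ be blocks of two symplectic or split odd special orthogonal groups $G$ and $G'$,
of any ranks and over any $p$-adic fields.
If they have the same shape, then $C^*(G)_\fs$ and $C^*(G')_{\fs'}$ are strongly Morita equivalent.
The equivalence matches the tempered representations, and the unitary representations of good parity.
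\end{thm}

Both results rest on the following theorem, which has nothing to do with classical groups.
Write $H(k)$ for the affine Hecke algebra of a root datum with parameters $q_s = e^{k_s}$,
and $C^*(H(k))$ for its enveloping $C^*$-algebra.

\begin{thm}[see Theorem \ref{flow}]\label{hecke}
For every root datum, there are finitely many linear forms in $k$ with the following property.
If each of them has the same sign ($+$, $-$ or $0$) at $k$ and at $k'$, then
$C^*(H(k)) \cong C^*(H(k'))$.
In particular, $C^*(H(k)) \cong C^*(H(ck))$ for all $c > 0$,
and only finitely many isomorphism classes occur as $k$ varies.
\end{thm}

One consequence is that for any split reductive group, $E_8$ for instance,
the Iwahori block of the full $C^*$-algebra is, up to strong Morita equivalence,
the same over all non-archimedean local fields of all characteristics (Corollary \ref{types}).
\vskip 10pt

The closest earlier results are the following.
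Using Lusztig's reduction to graded Hecke algebras \cite{Lu},
Barbasch and Moy \cite{BM1, BM2} described the \emph{set} of irreducible unitary Iwahori-spherical representations
in terms that do not involve the residue field.
Building on Opdam's scaling maps \cite{O}, Solleveld \cite{S1} treated arbitrary positive parameters,
and proved that the \emph{reduced} $C^*$-algebras of $H(k)$ and $H(ck)$ are isomorphic.
His proof uses the Plancherel isomorphism, which has no counterpart for the full algebra.
The scaling maps themselves are defined only locally on the space of central characters.
\vskip 10pt

Our argument is modeled on Moser's path method \cite{Mos}, and needs no knowledge of the unitary dual.
Join $k$ to $k'$ by a path $k(t)$.
The algebra $H(k(t))$ is controlled by an arrangement of hypersurfaces in a complex torus,
namely the zeros and poles of the $c$-functions.
These hypersurfaces move with $t$, but their pattern of intersections does not change.
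We construct a polynomial vector field which follows all of them at once (Lemma \ref{field}).
It yields a derivation of the family $H(k(t))$ lifting $d/dt$, which we can make compatible with the involution.
This is a polynomial differential equation for the generators $T_s$, and it makes sense in any $C^*$-algebra.
The quadratic relations keep its solutions bounded, so they exist for all time and give the isomorphism.
\par

To deduce Theorem \ref{shape}, we pass from blocks to Hecke algebras by Heiermann's equivalences \cite{H1}.
We need to know that these respect positivity.
They respect hermitian duals by Opdam--Solleveld \cite{OS},
and Ciubotaru \cite{Ciu} has proved the transfer of unitarity for a large class of types.
As we need explicit algebras for all $p$, we adapt the signature argument of \cite{V, BM1, Ciu}.
The signs on the tempered representations are fixed by inducing to larger groups, a device we take from \cite{T2, AM}.
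Theorem \ref{main} then follows by counting the blocks of each shape.
\par

We should say what is not proved here.
We do not list the irreducible unitary representations.
We show that the set, its topology and the algebra need only be determined for one field.
Like \cite{AM}, Theorems \ref{main} and \ref{shape} use Arthur's classification \cite{Ar}.
Theorem \ref{hecke} and Corollary \ref{types} do not.

\section{Preliminaries}
Unless stated otherwise, $F$ is a $p$-adic field with residue field of order $q$.
Hermitian forms are conjugate-linear in the first variable.
For $C^*$-algebras, Morita equivalence means strong Morita equivalence.

\subsection{Group $C^*$-algebras}\label{sec.cstar}
Let $G$ be a reductive $p$-adic group, with Hecke algebra $\HH(G)$.
Fix a block $\fs$, and a compact open subgroup $J$ which fixes a nonzero vector in every irreducible representation in $\fs$.
Let $e \in \HH(G)$ be the $\fs$-component of the idempotent of $J$, and put $B = e\HH(G)e$.
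The functor $\pi \mapsto e\pi$ is an equivalence from $\fs$ to the category of $B$-modules.
The algebra $eC^*(G)e$ is a full corner of $C^*(G)_\fs$.
It is the completion of $B$ for the norm $\sup_\pi \|\pi(b)\|$,
where $\pi$ runs over the irreducible unitary representations in $\fs$.
\par

If a $*$-algebra is finite over its center, its irreducible Hilbert space representations are finite-dimensional,
by Schur's lemma. This applies to all the Hecke algebras below.

\subsection{Affine Hecke algebras}
Fix a reduced based root datum $(X,R,X^\vee,R^\vee)$ with Weyl group $W$.
Let $W^e = X \rtimes W$, and let $S \subset W^e$ be the set of simple affine reflections.
A \emph{parameter} is a function $k \colon S \to \R$ which is constant on $W^e$-conjugacy classes.
The algebra $H = H(k)$ has a basis $\{T_w\}_{w \in W^e}$ with
\[
(T_s+1)(T_s-e^{k_s}) = 0, \qquad T_wT_{w'} = T_{ww'} \ \text{ if the lengths add}, \qquad T_w^* = T_{w^{-1}}.
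\]
Let $q_w$ be the product of the $e^{k_s}$ over a reduced expression of $w$.
\par

Let $A = \C[X]$, with basis $\{\theta_x\}$.
It is the ring of functions on $\TT = \Hom(X,\C^\times)$, whose maximal compact subgroup we call $\TT_\un$.
Write $a \mapsto \bar a$ for the conjugate-linear automorphism of $A$ with $\bar\theta_x = \theta_{-x}$.
For a simple root $\beta$ with reflection $s$, set
\[
u_\beta = e^{(k_s+k_{s'})/2}, \qquad v_\beta = e^{(k_s-k_{s'})/2}, \qquad
c_\beta = \frac{(u_\beta-\theta_{-\beta})(v_\beta+\theta_{-\beta})}{(1-\theta_{-\beta})(1+\theta_{-\beta})}.
\]
Here $s' = s$ unless $\beta^\vee \in 2X^\vee$.
In that case $s$ is an end of a component of type $\widetilde{C}_m$ ($m \geq 1$), and $s'$ is the other end.
We extend $u$ and $v$ to $W$-invariant functions on $R$.
The following facts are standard; see \cite[Sections 3, 5]{Lu} and \cite{O, S1}.

\begin{itemize}
\item[(H1)]
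$A$ is a subalgebra of $H$, we have $H = \bigoplus_{w \in W} T_wA$, and the center of $H$ is $A^W$.
There is an embedding of algebras $H \subset \Frac(A) \rtimes W$, which is the identity on $A$, such that
$T_s+1 = (1+s)c_\beta$ for every simple root $\beta$.
In particular, $A$ is its own centralizer.
\item[(H2)]
We have $z^* = \bar z$ for $z \in A^W$.
Define $E \colon H \to A$ by $E(\sum_w T_wa_w) = a_1$. Then
\[
E\left((T_wa)^*\,T_{w'}a'\right) = \delta_{w,w'}\,q_w\,\bar a a' \qquad (w,w' \in W,\ a,a' \in A).
\]
Evaluated on $\TT_\un$, this is the unitarity of the principal series.
\item[(H3)]
A finite-dimensional module is \emph{tempered} if $\log|x|$ lies in the closed cone spanned by the negative coroots,
for each of its $A$-weights $x \in \TT$.
Irreducible tempered modules are unitary.
\end{itemize}

For $Q > 1$, let $H^{\mathrm{A}}_m(Q)$ be the algebra of the root datum of $\GL_m$ with parameter $Q$.
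For $\alpha^+ \geq \alpha^- \geq 0$, let $H^{\mathrm{B}}_m(Q;\alpha^+,\alpha^-)$ be the algebra
with $X = \Z^m$ and $R = \{\pm e_i \pm e_j, \pm e_i\}$,
where $(u,v) = (Q,1)$ on the roots $\pm e_i \pm e_j$ and $(u,v) = (Q^{\alpha^+},Q^{\alpha^-})$ on the roots $\pm e_i$.

\subsection{Representations of classical groups}\label{sec.classical}
We use the notation $\times$, $\rtimes$ and $\rho \boxtimes S_a$ of \cite{AM}.
For a unitary supercuspidal representation $\rho$ of $\GL_d(F)$,
let $\St_a(\rho)$ be the discrete series representation with parameter $\rho \boxtimes S_a$.
The derivative $D_{\rho|\cdot|^x}(\pi)$ is the coefficient of $\rho|\cdot|^x$ in the semisimplified Jacquet module of $\pi$.
We need three facts from \cite{Ar, At, Moe, MT, X}.

\begin{itemize}
\item[(C1)]
The supercuspidal representations $\sigma$ of $G_n(F)$ are parametrized by pairs $(\phi,\ep)$ as follows.
The parameter $\phi$ is a multiplicity-free sum of representations $\rho \boxtimes S_a$
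which are self-dual of the type of $\widehat{G}_n$, and $\det\phi = 1$.
The signs $\ep(\rho \boxtimes S_a)$ have product $1$, and $\ep(\rho \boxtimes S_2) = -1$.
If $\rho \boxtimes S_a \subset \phi$ with $a > 2$, then $\rho \boxtimes S_{a-2} \subset \phi$, with the opposite sign.
For self-dual $\rho$, the representation $\rho|\cdot|^x \rtimes \sigma$ reduces at exactly one $x = \alpha(\rho,\sigma) \geq 0$.
It equals $(a+1)/2$ for the largest $a$ with $\rho \boxtimes S_a \subset \phi$.
If there is no such $a$, it is $0$ when $\rho$ has the type of $\widehat{G}_n$, and $1/2$ otherwise.
\item[(C2)]
Let $\delta$ be a discrete series representation with $D_{\rho|\cdot|^x}(\delta) \neq 0$, where $x \in \R$.
Then $x > 0$ and $\rho \boxtimes S_{2x+1}$ occurs in the parameter of $\delta$.
The constituents of $D_{\rho|\cdot|^x}(\delta)$ are tempered, and are killed by $D_{\rho|\cdot|^x}$.
\item[(C3)]
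Let $\pi$ be irreducible and tempered, and let $\rho \boxtimes S_b$ be self-dual of the type opposite to $\widehat{G}_n$.
Then $\St_b(\rho)|\cdot|^s \rtimes \pi$ is irreducible and unitary for $0 \leq s < 1/2$,
and its constituents at $s = 1/2$ are unitary.
\end{itemize}

A block $\fs$ of $G = G_n(F)$ is the inertial class of a unitary supercuspidal representation
\[
\sigma_M = \rho_1^{\boxtimes m_1} \boxtimes \dots \boxtimes \rho_r^{\boxtimes m_r} \boxtimes \sigma
\]
of a standard Levi subgroup $M$.
Here $m_i \geq 1$, and $\rho_i$ is not an unramified twist of $\rho_j$ or $\rho_j^\vee$ for $i \neq j$.
Let $f_i$ be the number of unramified characters fixing $\rho_i$, and put $Q_i = q^{f_i}$.
If no unramified twist of $\rho_i$ is self-dual, we say that $i$ has type A.
Otherwise $i$ has type B, and there are exactly two self-dual twists $\rho_i^\pm$.
We then put $\alpha_i^\pm = \alpha(\rho_i^\pm,\sigma)$, and arrange that $\alpha_i^+ \geq \alpha_i^-$ and $\rho_i = \rho_i^+$.
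\par

The \emph{shape} of $\fs$ is the multi-set formed by the integers $m_i$ for $i$ of type A,
and the triples $(m_i,\alpha_i^+,\alpha_i^-)$ for $i$ of type B.
An irreducible representation in $\fs$ is \emph{of good parity} if and only if all indices have type B,
and its cuspidal support consists of $\sigma$ and of representations $\rho_i^\pm|\cdot|^x$ with $x \in \alpha_i^\pm+\Z$.

\subsection{Heiermann's theorem}
Let $H_\fs$ be the tensor product over $i$ of $H^{\mathrm{A}}_{m_i}(Q_i)$
or $H^{\mathrm{B}}_{m_i}(Q_i;\alpha_i^+,\alpha_i^-)$, according to the type.
Its torus $\TT$ is identified with the set of unramified twists of $\sigma_M$.
A factor $\rho_i|\cdot|^z$ corresponds to the coordinate $Q_i^{z}$, up to a uniform choice of sign of $z$ which plays no role.
Thus $\rho_i^\pm|\cdot|^x$ corresponds to $\pm Q_i^x$.
\par

Let $M^1 \subset M$ be the common kernel of the unramified characters,
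and let $\Pi_M$ be compactly induced from an irreducible summand of $\sigma_M|_{M^1}$.
Then $\End_M(\Pi_M) = A$.
For a standard Levi subgroup $L \supset M$, let $\Pi_L$ be the normalized parabolic induction of $\Pi_M$ to $L$.
By a theorem of Bernstein, $\Pi = \Pi_G$ is a projective generator of $\fs$.

\begin{thm}[{\cite{H1, H2}, see also \cite{S2, AMS}}]\label{heiermann}
The action of $A$ extends to an isomorphism $j \colon H_\fs \to \End_G(\Pi)^{\mathrm{op}}$.
It maps the parabolic subalgebra $H_L$ onto $\End_L(\Pi_L)^{\mathrm{op}}$.
The equivalence $V \mapsto \Pi \otimes_{H_\fs} V$ and its inverse preserve temperedness.
The same holds for general linear groups.
\end{thm}

When $\alpha^+ = \alpha^- = 0$, the references write $H^{\mathrm{B}}_m(Q;0,0)$
as the crossed product of an algebra of type $D_m$ by $\Z/2\Z$.

\section{Main Theorem for affine Hecke algebras}
In this section the root datum is arbitrary.

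\subsection{Statement}
Fix two parameters $k$, $k'$, and put $k(t) = (1-t)k+tk'$ for $0 \leq t \leq 1$.
Let $\Lambda$ be the ring of smooth complex functions on $[0,1]$.
We consider finite sets $\DD$ of triples $(\beta,\ep,\ell)$,
where $\beta \in X \setminus \{0\}$, $\ep \in \{\pm1\}$, and $\ell \in \Lambda$ is real-valued.
A subset $C = \{(\beta_i,\ep_i,\ell_i)\}$ is a \emph{circuit} if $(\beta_i)$ is a minimal linearly dependent family.
We then choose a nonzero integral relation $\sum n_i\beta_i = 0$, and set $\ell_C = \sum n_i\ell_i$.
We call $\DD$ \emph{admissible} if
\begin{itemize}
\item
it contains $(\beta,\pm1,0)$, $(\beta,1,\log u_\beta)$ and $(\beta,-1,\log v_\beta)$ for all $\beta \in R$,
where $u_\beta$ and $v_\beta$ are computed from $k(t)$;
\item
it is stable under the action of $W$ and of $-1$ on the first entry;
\item
for each circuit $C$, the function $\ell_C$ vanishes everywhere or nowhere.
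\end{itemize}

\begin{thm}\label{flow}
Suppose that an admissible set $\DD$ exists.
Let $\Gamma$ be a finite group of automorphisms of $W^e$ preserving $S$, $k$ and $k'$.
Then there are $\Gamma$-equivariant isomorphisms
\[
\Phi_t \colon C^*(H(k(t))) \xrightarrow{\sim} C^*(H(k)) \qquad (0 \leq t \leq 1)
\]
such that $\Phi_0$ is the identity and each $\Phi_t(T_w)$ is a smooth function of $t$.
\end{thm}

This implies Theorem \ref{hecke}.
Indeed, let $\DD$ consist of the triples listed in the first condition.
Each $\ell_C$ is then the value at $k(t)$ of one of finitely many linear forms, which depend only on the root datum.
A linear form with the same sign at $k$ and $k'$ has constant sign on the segment between them.

\subsection{A key observation}
Put $\bA = \Lambda[X]$.
Let $\bH$ be the affine Hecke algebra over $\Lambda$ with parameter $k(t)$.
For $a \in \bH$, we write $a_t \in H(k(t))$ for its value at $t$.
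A \emph{connection} on a $\Lambda$-algebra is a $\C$-linear derivation whose restriction to $\Lambda$ is $d/dt$.
An average of connections is a connection.
For $d = (\beta,\ep,\ell) \in \DD$, set
\[
f_d = \theta_\beta-\ep e^{\ell} \in \bA.
\]

\begin{lem}\label{field}
There is a connection $\fd$ on $\bA$, commuting with $W$ and with $a \mapsto \bar a$,
such that $\fd(f_d) \in f_d\bA$ for all $d \in \DD$.
\end{lem}
\begin{proof}
Call a subset $I \subset \DD$ \emph{consistent} if $\ell_C = 0$ for every circuit $C \subset I$.
The relations given by circuits span all linear relations among the first entries of $I$.
Hence, for consistent $I$, there is an additive map $\lambda_I \colon X \to \Lambda$
with $\lambda_I(\beta) = d\ell/dt$ for all $(\beta,\ep,\ell) \in I$.
The connection $\fd_I$ defined by $\fd_I(\theta_x) = \lambda_I(x)\theta_x$ satisfies
\[
\fd_I(f_d) = \frac{d\ell}{dt}\,f_d \qquad \text{for } d = (\beta,\ep,\ell) \in I.
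\]
Put $b_I = \prod_{d \notin I} f_d$.
The derivation $b_I\fd_I$ then preserves the ideal $f_d\bA$ for every $d \in \DD$.
\par

We claim that the elements $b_I$, for consistent $I$, generate the unit ideal.
Let $\mm$ be a maximal ideal of $\bA$, and let $I = \{d \mid f_d \in \mm\}$.
Then $b_I \notin \mm$, so it is enough to see that $I$ is consistent.
For a circuit $C \subset I$, we have
\[
1 = \prod_i \theta_{\beta_i}^{n_i} \equiv \pm e^{\ell_C} \pmod{\mm}.
\]
Thus $1 \mp e^{\ell_C}$ is not a unit of $\Lambda$, and so it vanishes at some $t$.
Then $\ell_C(t) = 0$, and admissibility gives $\ell_C = 0$. This proves the claim.
\par

Write $1 = \sum_I g_Ib_I$ with $g_I \in \bA$.
Then $\sum_I g_Ib_I\fd_I$ is a connection preserving all the ideals $f_d\bA$.
These ideals are permuted by $W$ and by $a \mapsto \bar a$, so we conclude by averaging.
\end{proof}

\begin{prop}\label{connection}
There is a connection $\nabla$ on $\bH$ which commutes with $*$ and with $\Gamma$.
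If $\Gamma$ is trivial, it can be chosen to agree with $\fd$ on $\bA^W$.
\end{prop}
\begin{proof}
Let $\Delta = \prod_{\beta \in R}(1-\theta_{2\beta})$.
By (H1), applied for each $t$, the algebra $\bH$ is the subalgebra of $\bA[\Delta^{-1}] \rtimes W$
generated by $\bA$ and the elements $T_s+1 = (1+s)c_\beta$.
Since $\fd$ commutes with $W$, it extends to a connection on this crossed product which kills $W$.
The four factors of $c_\beta$ are of the form $\pm f_d$.
Hence $\fd(c_\beta) = c_\beta g_\beta$ for some $g_\beta \in \bA$, and
\[
\fd(T_s) = (T_s+1)g_\beta \in \bH.
\]
So $\fd$ restricts to a connection on $\bH$.
The maps $a \mapsto \fd(a^*)^*$ and $\gamma\fd\gamma^{-1}$, for $\gamma \in \Gamma$, are connections as well.
Let $\nabla$ be the average of $\fd$ over the finite group generated by $*$ and $\Gamma$.
The last assertion holds because $z^* = \bar z$ on $\bA^W$.
\end{proof}

\subsection{Proof of Theorem \ref{flow}}
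Choose a finite set $\Sigma \subset W^e$, stable under inversion and under $\Gamma$,
which consists of $S$ and of generators of the group of elements of length zero.
That group is finitely generated and abelian.
So $\bH$ is the quotient of the free algebra $\Lambda\langle Y_w \mid w \in \Sigma\rangle$
by an ideal with finitely many generators $r_1,\dots,r_N$.
Set $Y_w^* = Y_{w^{-1}}$.
Lift $\nabla$ to a connection $\widetilde\nabla$ on the free algebra.
After averaging, it commutes with $*$ and with $\Gamma$.
Write $\widetilde\nabla(Y_w) = P_w(t;Y)$.
\par

Let $\mathcal{B}$ be a unital $C^*$-algebra. Consider the differential equation
\[
\tag{$\ast$}
\frac{dy_w}{dt} = P_w(t;y) \qquad (w \in \Sigma)
\]
in the Banach space $\mathcal{B}^\Sigma$.
Its right-hand side is polynomial in $y$.
Hence solutions are unique, and they exist as long as they stay bounded.
Take as initial value, at some time $t_0$, the images of the $T_w$ under a unital $*$-homomorphism $H(k(t_0)) \to \mathcal{B}$.
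\par

The family $(y_{w^{-1}}^*)_w$ is a solution with the same initial value, so $y_w^* = y_{w^{-1}}$.
Since $\widetilde\nabla$ lifts $\nabla$, each $\widetilde\nabla(r_i)$ is a finite sum of terms $a\,r_j\,b$.
Therefore the functions $r_i(t;y(t))$ satisfy a homogeneous linear differential equation in $\mathcal{B}^N$
with continuous coefficients.
They vanish at $t_0$, and hence for all $t$.
In other words, $T_w \mapsto y_w(t)$ defines a $*$-homomorphism $H(k(t)) \to \mathcal{B}$.
In particular, $\|y_s(t)\| \leq \max(1,e^{k_s(t)})$ for $s \in S$, and the other $y_w(t)$ are unitary.
So the solution exists on all of $[0,1]$.
\par

Apply this to $\mathcal{B} = C^*(H(k))$ with $y_w(0) = T_w$.
We obtain $*$-homomorphisms $\Phi_t$ with $\Phi_t(T_w) = y_w(t)$.
Now fix $t_1$, and let $z$ be the solution in $C^*(H(k(t_1)))$ with $z_w(t_1) = T_w$.
It gives $\Psi \colon C^*(H(k)) \to C^*(H(k(t_1)))$ with $\Psi(T_w) = z_w(0)$.
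Unital $*$-homomorphisms carry solutions of $(\ast)$ to solutions.
By uniqueness, $\Psi(y(t)) = z(t)$ and $\Phi_{t_1}(z(t)) = y(t)$ for all $t$.
Taking $t = t_1$ in the first equation and $t = 0$ in the second, we see that $\Psi$ is inverse to $\Phi_{t_1}$.
Finally, for $\gamma \in \Gamma$, the family $(\gamma^{-1}(y_{\gamma w}))_w$ solves $(\ast)$ with the same initial value as $y$.
So $\Phi_t$ is equivariant.
This proves Theorem \ref{flow}.

\subsection{The motion of weights}
Assume that $\Gamma$ is trivial, and that $\nabla = \fd$ on $\bA^W$.
The connection $\fd$ is a time-dependent vector field on $\TT$.
Its integral curves $x(t)$ are characterized by $\frac{d}{dt}a_t(x(t)) = (\fd a)_t(x(t))$ for all $a \in \bA$.

\begin{prop}\label{weights}
Let $V$ be an irreducible representation of $C^*(H(k))$, and let $V_t$ be its pullback by $\Phi_t$.
The weights of $V_t$, counted with multiplicity, move along integral curves $x(t)$ of $\fd$. Moreover:
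\begin{enumerate}
\item if $\theta_\beta(x(t)) = \ep e^{\ell(t)}$ holds at $t = 0$ for some $(\beta,\ep,\ell) \in \DD$, it holds for all $t$;
\item if $\overline{x(t)}{}^{-1} = w\,x(t)$ holds at $t = 0$ for some $w \in W$, it holds for all $t$.
\end{enumerate}
\end{prop}
\begin{proof}
By $(\ast)$, we have $\frac{d}{dt}\Phi_t(a_t) = \Phi_t((\nabla a)_t)$ for $a \in \bH$.
Let $z_1,\dots,z_N$ generate $A^W$, so that each $\fd(z_i)$ is a polynomial in them with coefficients in $\Lambda$.
Let $\chi_t$ be the central character of $V_t$, and let $x(t)$ be the integral curve starting at a weight of $V$.
Then $(\chi_t(z_i))_i$ and $(z_i(x(t)))_i$ solve the same differential equation, with the same initial value.
Hence $\chi_t = Wx(t)$.
Since $\TT \to \TT/W$ is proper, $x(t)$ is defined on all of $[0,1]$.
The curves $wx(t)$ are integral curves, so any two of them coincide or never meet.
The multi-set of weights of $V_t$ is continuous in $t$ and lies on these curves. This gives the first assertion.
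Along $x(t)$, the function $f_d$ satisfies a homogeneous linear differential equation, which gives (1).
Both sides of the equation in (2) are integral curves, which gives (2).
\end{proof}

\subsection{Groups with types}
Here the local fields may have any characteristic.
Let $H(k)$ be the Hecke algebra of an affine Coxeter system, that is, take $X = \Z R$.
Let $\Omega$ be a finitely generated virtually abelian group acting by diagram automorphisms which preserve $k$,
and let $\mu$ be a unitary $2$-cocycle on $\Omega$.
Suppose that the Hecke algebra of a Bushnell--Kutzko type is $*$-isomorphic to $H(k) \rtimes_\mu \Omega$.
Ciubotaru \cite[Theorem 1.1]{Ciu} proved that the irreducible unitary representations containing the type
then correspond bijectively to the irreducible unitary modules.
By \cite{AFMO}, every block has such a type when $G$ splits over a tame extension
and $p$ is odd and prime to the order of the Weyl group (see \cite[Corollaries 1.2, 1.3]{Ciu}).

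\begin{cor}\label{types}
Consider two types, in reductive groups over two non-archimedean local fields,
whose Hecke algebras are $*$-isomorphic to $H(k) \rtimes_\mu \Omega$ and $H(ck) \rtimes_\mu \Omega$ with $c > 0$.
Then the corresponding summands of the full group $C^*$-algebras are Morita equivalent.
This applies to the Iwahori blocks of a split reductive group over any two such fields.
\end{cor}
\begin{proof}
Let $e$ be the idempotent of the first type.
The algebra $e\HH(G)e$ is a matrix algebra over $H(k) \rtimes_\mu \Omega$, and it is finite over its center.
By the bijection above, the norm of $eC^*(G)e$ is its enveloping norm.
So the summand is Morita equivalent to the twisted crossed product $C^*(H(k)) \rtimes_\mu \Omega$.
The same holds for the second type.
Now apply Theorem \ref{flow}, with $\Gamma$ the image of $\Omega$ in the group of diagram automorphisms.
\end{proof}

\section{Blocks of classical groups}

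\subsection{Statement}
We return to the setting of Theorem \ref{heiermann}, with $p$ arbitrary, and write $H = H_\fs$.
To apply Theorem \ref{flow}, we need the following auxiliary result.

\begin{prop}\label{transfer}
The functor $V \mapsto \Pi \otimes_H V$ induces a Morita equivalence between $C^*(H)$ and $C^*(G)_\fs$.
\end{prop}

In Sections \ref{sec.form} and \ref{sec.positive}, we also allow $G$ to be a general linear group or a standard Levi subgroup.
Put $P = e\Pi$. It is an invertible $(B,H)$-bimodule.

\subsection{An inner product on the generator}\label{sec.form}
For a simple root $\beta$ with reflection $s$, write $c_\beta = n_\beta/d_\beta$ in lowest terms, and put $r_s = sn_\beta$.
By (H1) and triangularity for the Bruhat order, the elements of $H$ supported on $\{1,s\}$ form $A+T_sA$.
It follows that $H \cap s\,\Frac(A) = r_sA$.

\begin{lem}\label{aut}
Let $\varphi$ be an automorphism of $H$ which fixes $A$ pointwise.
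\begin{enumerate}
\item We have $\varphi(r_s) = r_sz_s$ with $z_s = \pm\theta_{n\beta}$ for some $n \in \Z$. The elements $z_s$ determine $\varphi$.
\item $\varphi$ is the composite of a $*$-automorphism and an inner automorphism.
\end{enumerate}
\end{lem}
\begin{proof}
The module $r_sA$ consists of the $b \in H$ with $ab = b\,s(a)$ for all $a \in A$.
So $\varphi(r_s) = r_sz_s$ for a unit $z_s$ of $A$.
Since $r_s^2$ is a nonzero element of $A$, we have $z_s\,s(z_s) = 1$.
The roots of $H$ are primitive in $X$, so $z_s = \pm\theta_{n\beta}$.
The extension of $\varphi$ to $\Frac(A) \rtimes W$ sends $s$ to $sz_s$. This proves (1).
\par

Conjugation by $\theta_y$ multiplies $z_s$ by $\theta_{-\langle y,\beta^\vee\rangle\beta}$.
So we may assume that $n = 0$ for the roots $e_i-e_{i+1}$, and that $n \in \{0,1\}$ for the root $e_m$ of each factor of type B.
The element $\varphi(T_s)-T_s = s\,c_\beta(z_s-1)$ lies in $H$, and hence $d_\beta$ divides $z_s-1$.
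This forces $z_s = 1$, with two exceptions, both for $\beta = e_m$.
If $\alpha^- = 0 < \alpha^+$, then $z_s = \theta_\beta$ is also possible.
If $\alpha^- = \alpha^+ = 0$, then $z_s$ can be any of $\pm1$, $\pm\theta_\beta$.
\par

When $\alpha^- = 0$, the two ends of the diagram $\widetilde{C}_m$ have the same parameter,
and we can enlarge $X$ by $\omega = (\frac12,\dots,\frac12)$.
Conjugation by $\theta_{-\omega}$ has $z_s = \theta_\beta$.
Up to an inner automorphism it is the flip of the diagram, which is a $*$-automorphism.
When also $\alpha^+ = 0$, the generators at the two ends have square $1$.
Changing both their signs is a $*$-automorphism which fixes $A$ and has $z_s = -1$. This proves (2).
\end{proof}

The $L^2$ inner product on $\Pi_M$ gives an $A$-valued hermitian form
$g_M(x,y) = \sum_{\lambda \in X}(x\theta_\lambda,y)\theta_\lambda$.
Let $K$ be a special maximal compact subgroup in good position, and define
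\[
g(x,y) = \int_K g_M(x(k),y(k))\,dk \qquad (x,y \in \Pi).
\]
At a point of $\TT_\un$, this is the usual inner product on a unitarily induced representation.
It is $G$-invariant.
For each compact open subgroup $J$, the $A$-module $\Pi^J$ has a finite orthonormal basis.
\par

By (H2), the map $b \mapsto E(b\,\cdot)$ is a bijection from $H$ to $\Hom_A(H,A)$.
We can therefore define $h(x,y) \in H$ by
\[
E(h(x,y)a) = g(x,ya) \qquad \text{for all } a \in H.
\]

\begin{lem}\label{form}
The form $h$ is $G$-invariant, and satisfies $h(x,ya) = h(x,y)a$ and $h(y,x) = h(x,y)^*$.
It is nondegenerate, in the sense that $x \mapsto h(x,\cdot)$ is a bijection from $P$ to $P^{-1} = \Hom_H(P,H)$.
\end{lem}
\begin{proof}
Invariance and linearity are clear.
Composition with $E$ identifies $\Hom_H(P,H)$ with $\Hom_A(P,A)$, so $h$ is nondegenerate because $g$ is.
As $J$ can be taken arbitrarily small, it is enough to prove the symmetry on $P$.
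\par

The $B$-endomorphisms of $P^{-1}$ are given by $H$.
Hence $h(xa,y) = \varphi(a)^*h(x,y)$ for an automorphism $\varphi$ of $H$.
For $a \in A$, we have $g(xa,y) = \bar a\,g(x,y)$ and $E(a^*b) = \bar a\,E(b)$.
So $\varphi$ fixes $A$ pointwise.
\par

Let $r = r_s$. The map $a \mapsto s(E(r^*ar))$ is right $A$-linear on $H$, so it equals $E(b^*\,\cdot)$ for some $b \in H$.
Replacing $a$ by $\theta^*a$, with $\theta \in A$, multiplies it by $\bar\theta$.
This says that $b$ commutes with $A$, so $b \in A$. Therefore $E(r^*ar) = E(r^*r)\,s(E(a))$.
With $z_s$ as in Lemma \ref{aut}, we get
\[
g(xr,xr) = E\left(z_s^*r^*h(x,x)r\right) = \bar z_s\,E(r^*r)\,s(g(x,x)).
\]
For $x \neq 0$, the functions $g(xr,xr)$, $E(r^*r)$ and $s(g(x,x))$ are nonzero and non-negative on $\TT_\un$.
Hence $z_s = \pm\theta_{n\beta}$ is non-negative on $\TT_\un$, which means $z_s = 1$.
So $\varphi$ is the identity. Finally, $E(b^*) = \overline{E(b)}$ by (H2), and thus
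\[
E(h(y,x)^*a) = \overline{E(h(ya,x))} = \overline{g(ya,x)} = g(x,ya). \qedhere
\]
\end{proof}

A nondegenerate invariant hermitian form on a finite-dimensional module $V$ now gives one on $\pi = \Pi \otimes_H V$, by
\[
(x \otimes v, y \otimes v') = (v, h(x,y)v').
\]
This is a bijection between such forms.
Its inverse is given in the same way by $V = P^{-1} \otimes_B e\pi$,
where $P^{-1}$ carries the $B$-valued form $\langle h(x,\cdot),h(y,\cdot)\rangle = x\,h(y,\cdot) \in \End_H(P) = B$.
We call a unitary representation $\pi$ \emph{positive} if its inner product corresponds to a positive-definite form on $V$.

\subsection{Tempered representations are positive}\label{sec.positive}

\begin{lem}\label{methods}
\begin{enumerate}
\item
Let $\pi_L$ be an irreducible unitary representation in the block of a standard Levi subgroup $L \supset M$.
If it is positive, so is every constituent of its parabolic induction.
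If it is tempered and one constituent is positive, then $\pi_L$ is positive.
\item
Positivity does not depend on the choice of the isomorphism $j$.
\item
Let $\pi_s$, for $0 \leq s \leq 1/2$, be induced from a continuous family of unramified twists of a fixed representation.
Suppose that $\pi_s$ is unitary for $s < 1/2$, and that $\pi_0$ is positive.
Then every unitary constituent of $\pi_{1/2}$ is positive.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E_L$ and $h_L$ be the analogues of $E$ and $h$ for $L$.
Define an $H_L$-valued form on $H$ by $g^L(T_wa,T_{w'}a') = \delta_{w,w'}q_w\,a^*a'$.
Here $w$ and $w'$ are minimal in their cosets modulo $W_L$, and $a^*$ is taken in $H_L$.
By (H2), we have $E_L(g^L(b,b')) = E(b^*b')$.
A form which is $H_L$-linear in the second variable is determined by its image under $E_L$.
Hence $g^L$ is $H$-invariant, and
\[
g^L(1,h(x,y)) = \int_K h_L(x(k),y(k))\,dk,
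\]
since both sides have image $g(x,y)$.
So, if $\pi_L$ corresponds to $V_L$, the induced inner product corresponds to a form on $H \otimes_{H_L} V_L$
which is an orthogonal sum of positive multiples of the form on $V_L$.
If $\pi_L$ is tempered, the form on $V_L$ is definite, by Theorem \ref{heiermann} and (H3).
This proves (1). Taking $L = M$, we see that the representations induced from unitary twists of $\sigma_M$ are positive.
\par

By Lemma \ref{aut}, a second choice of $j$ changes the action on $\Pi$ into $x \cdot a = x\,u\gamma(a)u^{-1}$,
where $u \in H^\times$ and $\gamma$ is a $*$-automorphism.
The form $\gamma^{-1}(h(xu,yu))$ is hermitian and nondegenerate for the new action,
and it has the same positive representations as $h$.
Any two such invariant forms differ by a self-adjoint unit of $A^W$, that is, by a real constant.
For this form and the one attached to the new $j$, the constant is positive, by the case $L = M$ of (1). This proves (2).
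\par

Let $\mathbf{g} \in M_N(B)$ be the Gram matrix of a finite set of generators of $P^{-1}$ over $B$.
For unitary $\pi$, the operator $\pi(\mathbf{g})$ on $(e\pi)^N$ is self-adjoint of rank $\dim V$,
and $\pi$ is positive if and only if its eigenvalues are non-negative.
The characteristic polynomial of $\pi_s(\mathbf{g})$ is continuous in $s$.
For $s < 1/2$ its roots are real, and the number of nonzero roots is constant.
So the roots are non-negative for $s < 1/2$, and hence for $s = 1/2$. This proves (3).
\end{proof}

By (2), on a product of two groups we may take $j$, and hence $h$, to be a tensor product.
So if $\pi_1$ is positive, then $\pi_1 \boxtimes \pi_2$ is positive if and only if $\pi_2$ is.

\begin{lem}\label{tempered}
Every irreducible tempered representation $\pi$ of $G_n(F)$ is positive.
\end{lem}
\begin{proof}
We first show that $\St_a = \St_a(\rho)$ is positive, by induction on $a$. This is clear for $a \leq 1$.
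The complementary series $\St_a|\cdot|^s \times \St_a|\cdot|^{-s}$ has $\St_{a+1} \times \St_{a-1}$
as a constituent at $s = 1/2$ (see \cite{T1}).
So the positivity of $\St_{a+1}$ follows from that of $\St_a$ and $\St_{a-1}$, by Lemma \ref{methods}.
\par

For $\pi$ we argue by induction on $m_1+\dots+m_r$, for all blocks at once. The supercuspidal case is clear.
Write $\pi \subset \tau \rtimes \delta$, where $\delta$ is a discrete series representation
and $\tau$ is a product of discrete series representations of general linear groups.
Suppose that a factor of $\tau$ is supported on twists of $\rho_1$ or $\rho_1^\vee$.
Then $\pi \subset \St_a(\rho) \rtimes \pi'$, with $\rho$ a unitary twist of $\rho_1$ and $\pi'$ tempered.
In this case Lemma \ref{methods} (1) applies.
\par

Suppose that there is no such factor.
Since $\pi$ is a quotient of $\Pi$, there is an embedding $\pi \hookrightarrow \rho|\cdot|^x \rtimes \pi'$
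with $\rho$ a unitary unramified twist of $\rho_1^\vee$, $x$ real and $\pi'$ irreducible.
Put $D = D_{\rho|\cdot|^x}$. Then $\pi' \leq D(\pi) \leq \tau \rtimes D(\delta)$.
By (C2), the number $a = 2x+1$ is an integer $\geq 2$, and $\rho \boxtimes S_a$ is self-dual of the type of $\widehat{G}_n$.
Moreover, $\pi'$ is tempered and $D(\pi') = 0$.
In the Grothendieck group, consider
\[
I = \rho|\cdot|^x \times \St_{a-2} \rtimes \pi', \qquad
I_1 = \St_{a-2} \rtimes \pi, \qquad
I_2 = \St_{a-1}|\cdot|^{1/2} \rtimes \pi'.
\]
We have $I_1 \leq I$ and $I_2 \leq I$.
The geometric lemma gives $D(I) = \St_{a-2} \rtimes \pi' = D(I_2)$ and $D(I_1) \neq 0$.
Hence some constituent of $I_1$ has nonzero derivative, and it must occur in $I_2$.
\par

By induction, $\pi'$ is positive, and so is $\St_{a-1} \rtimes \pi'$.
By (C3) and Lemma \ref{methods} (3), all constituents of $I_2$ are positive.
Thus $I_1$ has a positive constituent.
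By Lemma \ref{methods} (1), the representation $\St_{a-2} \boxtimes \pi$ is positive, and hence so is $\pi$.
The Levi subgroups used here are standard, because the copies of $\rho_1$ come first in $\sigma_M$.
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}
Let $N$ be a finitely generated projective right $B$-module with a nondegenerate $B$-valued hermitian form.
If $\pi$ has finite length and carries a nondegenerate invariant hermitian form,
then $N \otimes_B e\pi$ is a nondegenerate hermitian space.
Let $\rk_N(\pi)$ be its dimension, and $\sig_N(\pi)$ its positive index minus its negative index.
The next lemma is Vogan's \cite{V}; see \cite{BM1} and \cite[Section 3]{Ciu} for $p$-adic groups.
We recall the proof, since we need it for all $N$.

\begin{lem}\label{vogan}
Let $\pi$ be an irreducible representation in $\fs$ with a nondegenerate invariant hermitian form.
There are integers $a_i$ and irreducible tempered representations $\tau_i$ in $\fs$, taken with their inner products, such that
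$\sig_N(\pi) = \sum_i a_i\,\sig_N(\tau_i)$ for all $N$.
\end{lem}
\begin{proof}
Write $\pi$ as the Langlands quotient of $I_1$, where $I_t = \Ind(\tau \otimes t\nu)$ with $\tau$ tempered.
We may assume that $\nu \neq 0$.
The long intertwining operator, multiplied by a power of $t$, gives an analytic family of invariant hermitian forms on $I_t$
for $0 \leq t \leq 1$. It is degenerate for finitely many $t$.
Let $Y_t^i$ be the layers of the Jantzen filtration, with their nondegenerate forms.
For $t > 0$ the layer $Y_t^0$ is the Langlands quotient, and we choose the sign so that $Y_1^0 = \pi$.
The functor $N \otimes_B e(\cdot)$ is exact and commutes with hermitian duals, so it respects these layers.
The signature just to the right of $t$ is therefore $\sum_i \sig_N(Y_t^i)$, and just to the left it is $\sum_i (-1)^i\sig_N(Y_t^i)$.
This gives
\[
\sig_N(\pi) = \sum_{i \geq 0} \sig_N(Y_0^i) + 2\sum_{0<t<1}\sum_{i \text{ odd}} \sig_N(Y_t^i) - \sum_{i \geq 1}(-1)^i\sig_N(Y_1^i).
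\]
If $U \subset Y$ is an isotropic subrepresentation, then $\sig_N(Y) = \sig_N(U^\perp/U)$.
So each term on the right is a signed sum, independent of $N$, of signatures of irreducible constituents.
These are either tempered, or have a Langlands exponent $\nu'$ with $\|\nu'\|^2 \leq \|\nu\|^2-c$,
where $c > 0$ depends only on $\fs$ (\cite[Lemma 3.2]{Ciu}). We conclude by induction.
\end{proof}

Let $\pi = \Pi \otimes_H V$ be as in the lemma, and put
\[
d(N) = \rk_N(\pi)-\sum_i a_i\,\rk_N(\tau_i).
\]
If all the spaces $N \otimes_B e\tau_i$ are positive-definite, then $d(N)$ is twice the negative index of $N \otimes_B e\pi$.
This is the case for the following two families.
\begin{itemize}
\item
$N = e'\HH(G)e$, where $e'$ is the idempotent of an irreducible representation of a compact open subgroup.
Here $N \otimes_B e\pi = e'\pi$.
\item
$N = e''P^{-1}$, where $e'' \in H$ is a self-adjoint idempotent.
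Here $N \otimes_B e\pi = e''V$, and we use Lemma \ref{tempered}.
\end{itemize}
For each family separately, the functions $\rk_N$ span the space of rank functions of all finitely generated projective modules.
For the first family this is the abstract Selberg principle \cite[Lemma 2.4, Proposition 2.5]{Ciu},
and for the second it is \cite[Section 1.3, Theorem 5.4]{Ciu}.
Hence $d$ vanishes on one family if and only if it vanishes on the other.
That is, the form on $\pi$ is positive-definite if and only if the form on $V$ is.
\par

It follows that $h(x,x) \geq 0$ in every irreducible representation of $C^*(H)$.
So $P \otimes_H C^*(H)$ is a Hilbert $C^*(H)$-module, and it is full because $P$ is a generator.
Its algebra of compact operators is the completion of $B = P \otimes_H P^{-1}$
for the supremum of the operator norms on the spaces $P \otimes_H V$, with $V$ irreducible and unitary.
These are exactly the spaces $e\pi$ with $\pi$ irreducible and unitary in $\fs$.
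By Section \ref{sec.cstar}, the completion is $eC^*(G)e$.
This proves Proposition \ref{transfer}.

\subsection{Proof of Theorem \ref{shape}}\label{sec.proofshape}
The algebra $C^*(H_\fs)$ is the maximal tensor product of the enveloping $C^*$-algebras of the factors of $H_\fs$.
Corresponding factors of $H_\fs$ and $H_{\fs'}$ differ only in that $Q$ is replaced by some $Q' > 1$.
Put $Q_t = Q^{1-t}Q'^{\,t}$.
Let $\DD$ consist of the triples required in the definition of admissibility.
For a factor of type B, add the triples
\[
(\pm e_i,\ \pm1,\ y\log Q_t), \qquad y \in \tfrac12\Z, \quad |y| \leq y_0.
\]
Choose $y_0$ so that $\|\theta_{\pm e_i}\| \leq Q_t^{y_0}$ in the enveloping $C^*$-algebras at $t = 0$ and $t = 1$.
All the functions $\ell$ are constant multiples of $\log Q_t > 0$, so $\DD$ is admissible.
Theorem \ref{flow} and Proposition \ref{transfer} now give the Morita equivalence.
\par

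By Proposition \ref{weights} (1), a coordinate $\pm Q^y$ of a weight, with $y \in \frac12\Z$ and in a factor of type B,
moves to $\pm Q'^{\,y}$. The converse holds as well.
Hence representations of good parity are matched.
\par

Let $\pi$ be tempered. Discrete series representations are of good parity.
So, up to the action of $W$, a weight $x$ of the module of $\pi$ consists in each factor of coordinates $\pm Q^y$ as above, and of strings
\[
(\zeta Q^{(a-1)/2}, \zeta Q^{(a-3)/2}, \dots, \zeta Q^{-(a-1)/2}), \qquad |\zeta| = 1.
\]
By Proposition \ref{weights} (1), each string moves as a string with ratio $Q_t$ and some center $\zeta(t)$.
We have $\bar x^{-1} = wx$, where $w$ reverses the strings and inverts the other coordinates.
So $|\zeta(t)| = 1$ by Proposition \ref{weights} (2).
Therefore, in each factor, $\log|x(t)|$ is a positive multiple of $\log|x(0)|$.
By (H3) and Theorem \ref{heiermann}, the image of $\pi$ is tempered.
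The same argument applies with time reversed.
This proves Theorem \ref{shape}.

\section{Counting the blocks}
In this section the residue characteristics of $F$ and $F'$ are odd.

\subsection{Self-dual representations of the Weil group}
The quadratic characters of $F^\times$ form a group $(\Z/2\Z)^2$.
Let $\eta$ be its non-trivial unramified element.
We identify the groups for $F$ and $F'$ by an isomorphism preserving $\eta$.
Every other irreducible self-dual representation of $W_F$ has even dimension (\cite{P}).
A two-dimensional one is symplectic if and only if its determinant is trivial.

\begin{lem}\label{dim2}
Let $\rho^\pm$ be the two self-dual unramified twists of an irreducible self-dual representation of $W_F$ of dimension two.
Then $\{\det\rho^+,\det\rho^-\}$ is $\{1,1\}$, $\{1,\eta\}$, or $\{\chi,\chi\}$ with $\chi$ ramified.
Each of these four possibilities occurs for infinitely many inertial classes.
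\end{lem}
\begin{proof}
Put $\rho = \rho^+$, and note that $\rho \cong \rho \otimes \det\rho$.
If $\rho \not\cong \rho \otimes \eta$, then $\rho^- = \rho \otimes \eta$ has the same determinant as $\rho$, and it is not $\eta$.
Otherwise $\rho$ is induced from a character $\xi$ of the unramified quadratic extension $F_2$, and $\det\rho^- = \eta\det\rho$.
Since $p$ is odd, the quadratic characters of $F_2^\times$ are Galois invariant, so $\xi^2 \neq 1$.
Self-duality then forces $\xi$ to be trivial on norms, and $\det\rho = \eta \cdot \xi|_{F^\times} \in \{1,\eta\}$.
\par

Conversely, let $F_\chi$ be the quadratic extension attached to $\chi \neq 1$.
There are characters $\xi$ of $F_\chi^\times$ with $\xi|_{F^\times}$ equal to either of $1$ and $\chi$,
and with $\xi^2$ of arbitrarily large conductor.
Their inductions are irreducible and self-dual, with determinants $\chi$ and $1$, respectively.
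They are invariant under twisting by $\eta$ if and only if $\chi = \eta$.
\end{proof}

\subsection{Blocks of a given shape}
Call a block of $G_n(F)$ \emph{quadratic} if all the $\rho_i$, and all the $\rho$ occurring in the parameter $\phi$ of $\sigma$,
are quadratic characters.
By (C1), our identification gives a shape-preserving bijection between the quadratic blocks of $G_n(F)$ and those of $G_n(F')$.

\begin{prop}\label{count}
If a block $\fs$ of $G_n(F)$ is not quadratic, then infinitely many non-quadratic blocks of $G_n(F')$ have the same shape.
\end{prop}
\begin{proof}
We choose representations $\rho_i'$ of $W_{F'}$ as follows.
\begin{itemize}
\item
If $\rho_i$ is a quadratic character, let $\rho_i'$ be the corresponding one.
\item
If $i$ has type A, let $\rho_i'$ be irreducible of the same dimension, with $(\det\rho_i')^2$ ramified.
\item
If $i$ has type B and $\dim\rho_i \geq 2$, use Lemma \ref{dim2} to choose two-dimensional representations $\rho_i'^{\pm}$
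of the same types (orthogonal or symplectic) as $\rho_i^\pm$.
When $\dim\rho_i = 2$, we also require that they have the same determinants.
\end{itemize}
In the last two cases there are infinitely many inertial classes to choose from, and we keep them distinct, also up to duality.
\par

Next we modify $(\phi,\ep)$.
Keep the summands built from quadratic characters.
Replace each $\rho_i^\pm \boxtimes S_a$ by $\rho_i'^{\pm} \boxtimes S_a$.
In both cases keep the sign. Discard all other summands.
The total dimension $\dim\phi+2\sum_i m_i\dim\rho_i$ has now dropped by an even number $2l$.
We restore it by adding $l$ summands $\rho \boxtimes S_1$,
where the $\rho$ are two-dimensional, of the type of $\widehat{G}_n$, and lie in new and distinct inertial classes.
\par

It remains to satisfy the conditions on signs and on the determinant in (C1).
If $l = 0$, neither the product of the signs nor the determinant has changed.
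If $l > 0$, the signs of the new summands are free, and we use them to make the product $1$.
For $\SO_{2n+1}$ the determinant is automatically trivial.
For $\Sp_{2n}$, the new summands can have arbitrary non-trivial quadratic determinants, by Lemma \ref{dim2}.
When $l \geq 2$, their product can therefore be prescribed.
Suppose that $l = 1$.
An index of type B with $\dim\rho_i \geq 4$ would lower the dimension by at least four, so there is none.
Hence we discarded exactly one summand, orthogonal of dimension two.
We give its determinant to the new summand.
\par

We obtain a block of $G_n(F')$, which has the shape of $\fs$ by the formula for reducibility points in (C1).
Since $\fs$ is not quadratic, at least one choice was made among infinitely many inertial classes not containing a quadratic character.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Proposition \ref{count} in both directions.
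For a given shape, the sets of non-quadratic blocks of $G_n(F)$ and of $G_n(F')$ are both empty or both countably infinite.
So the bijection of quadratic blocks extends to a shape-preserving bijection of all blocks.
By Theorem \ref{shape}, the algebras $C^*(G_n(F))$ and $C^*(G_n(F'))$ are Morita equivalent,
and the equivalence matches the tempered representations and the unitary representations of good parity.
By \cite[Theorem 1.1]{AM}, the latter are exactly the representations of Arthur type of good parity.
\par

It remains to turn this equivalence into an isomorphism.
The finite-dimensional irreducible unitary representations of $G_n(F)$ are its characters.
There is one for $\Sp_{2n}$, and there are four for $\SO_{2n+1}$.
They are of good parity and lie in quadratic blocks.
The module of such a character has a weight with trivial stabilizer in $W$,
and at most one irreducible module has a given weight of this kind.
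By Section \ref{sec.proofshape}, this weight moves to the weight of a character of $G_n(F')$.
So the equivalence matches characters with characters.
Since $n \geq 2$, both groups have property (T). Hence
\[
C^*(G_n(F)) = \C^c \oplus \mathcal{I}, \qquad C^*(G_n(F')) = \C^c \oplus \mathcal{I}',
\]
where $c$ is the number of characters, and $\mathcal{I}$ is Morita equivalent to $\mathcal{I}'$.
\par

We show that $\mathcal{I}$ is stable.
By \cite{R}, a separable $C^*$-algebra of finite nuclear dimension is stable
if it has no nonzero unital quotient and no nonzero bounded trace.
In each of its irreducible representations, $\mathcal{I}$ acts by compact operators on an infinite-dimensional space.
This excludes unital quotients.
It also excludes bounded traces, since such a trace would generate a finite von Neumann algebra of type I,
and so produce a finite-dimensional representation.
\par

The irreducible representations of $C^*(H_\fs)$ have bounded dimension.
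Those of a fixed dimension form a second countable locally compact Hausdorff space.
It maps continuously to $\TT/W$ with finite fibers, so its covering dimension is at most $2n$.
By \cite{W}, the decomposition rank of $C^*(H_\fs)$ is then at most $2n$.
This bound passes to Morita equivalent separable algebras, to direct sums and to ideals (\cite{KW}),
and it bounds the nuclear dimension.
\par

Thus $\mathcal{I}$ and $\mathcal{I}'$ are separable and stable.
By \cite{BGR}, a Morita equivalence between such algebras is induced by an isomorphism.
This proves Theorem \ref{main}.

\section{Remarks on the hypotheses}

\subsection{Two examples}
Some walls are necessary in Theorem \ref{hecke}.
Take the Iwahori--Hecke algebra of $\SL_3(F)$.
By property (T), its enveloping $C^*$-algebra has a one-dimensional direct summand.
At $k = 0$ one gets the $C^*$-algebra of the affine Weyl group, which is infinite and amenable, and there is no such summand.
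\par

Residue characteristic two cannot simply be included in the count of blocks.
The argument above shows that the unitary dual of $\SL_2(F)$ is the same space for all odd $p$.
Its non-Hausdorff connected components correspond to the inertial classes of quadratic characters.
There are two of them for odd $p$, and at least four for $p = 2$.

\subsection{Other groups}
Corollary \ref{types} compares individual blocks of all tame groups when $p$ is large.
To compare whole groups, one also has to count the blocks with a given Hecke algebra, including its cocycle.
For groups such as $\SL_3$ or $E_8$ this count involves the roots of unity in $F$, and we have not carried it out.

\begin{qu}
Let $G$ be a split reductive group.
Is there an integer $N$ such that, for $p$ prime to $N$, the isomorphism class of $C^*(G(F))$ depends only on $q$ modulo $N$?
\end{qu}

\end{document}
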